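\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\cc}{\mathsf c}
\newcommand{\sfs}{\mathsf s}
\newcommand{\eps}{\varepsilon}

\title{Boundary touching probability and exact exponent\\ for strongly connected clusters on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Orient the edges of $\bbZ^2$ independently and uniformly. The set of vertices reachable from the origin is a critical percolation cluster, but simulations place the strongly connected clusters in a different universality class. We determine their one-arm exponent. It equals $\frac{3}{4\pi^2}\arccos(s_*/2)^2-\frac1{12}=0.196493\ldots$, where $s_*$ is the real root of $s^3+s+1$, and it is transcendental. We also obtain an exact formula for the probability that a strongly connected cluster touches a random hole, and a uniform lower bound for touching rough boundaries. The derivation combines an arrow-reversal identity, Werner's uniqueness theorem for conformal restriction, and the conformal radii of boundary conformal loop ensembles. It takes as input the recently announced conformal invariance of bond percolation on $\bbZ^2$, and assumes nothing about the scaling limit of the oriented model.
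\end{abstract}

\section{Introduction}

Give each edge of $\bbZ^2$ one of its two directions, independently and with equal probabilities. Write $x\to y$ if there is a directed path from $x$ to $y$. The set $\{y:0\to y\}$ has the law of a cluster of Bernoulli bond percolation at $p=\frac12$ \cite{McD,Gri}, so the model is critical. The \emph{strongly connected cluster} (SCC) of $x$ is the set of $y$ with $x\to y$ and $y\to x$. Membership in it is not a monotone function of the arrows, and its geometry does not reduce to that of a percolation cluster.

Simulations \cite{dN,WL,NGZ} indicate that these clusters form a universality class of their own, shared by several directed lattices. Their fractal dimension is about $1.80$, against $\frac{91}{48}$ for percolation. Rigorous results separating strong from ordinary connectivity in high dimensions appear in \cite{LRS}. We know of no published prediction for the planar exponent.

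In this paper we compute it. Our starting point is the work of Ang, Sun, Yu and Zhuang \cite{ASYZ}, who found the conformal radius of a non-simple CLE loop jointly with the event that it touches the boundary, and deduced the nested-path exponent. Liu, Sun, Yu and Zhuang \cite{LSYZ} extended their formulae to boundary CLE. We show that the extended formulae also determine the probability that an SCC touches a boundary.

We rely on the convergence of critical bond percolation on $\bbZ^2$ to $\mathrm{SLE}_6$, proved in the recent preprint \cite{OAI}. It is stated as Theorem~\ref{thm:CI}, and all three theorems below depend on it.

Sections~\ref{sub:exp} and~\ref{sub:touch} contain the results, and Sections~\ref{sub:over} and~\ref{sub:out} the strategy and some questions. Section~\ref{sec:pre} collects the inputs. We prove the discrete identities in Section~\ref{sec:id}, the touching estimates in Section~\ref{sec:touch} and the exact formula in Section~\ref{sec:formula}. The exponent is deduced in Section~\ref{sec:exp}.

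\subsection{The exponent of strongly connected clusters}\label{sub:exp}

Let $s_*=-0.682327\ldots$ be the real root of $s^3+s+1$, and put
\begin{equation}\label{eq:xi}
\xi=\frac{3}{4\pi^2}\arccos\Big(\frac{s_*}{2}\Big)^2-\frac1{12}=0.196493\ldots
\end{equation}

\begin{theorem}\label{thm:main}
For the uniform orientation of $\bbZ^2$, as $n\to\infty$ and $|x|\to\infty$,
\[
\bbP[\text{the SCC of $0$ reaches distance }n]=n^{-\xi+o(1)},\qquad
\bbP[0\to x\text{ and }x\to0]=|x|^{-2\xi+o(1)}.
\]
\end{theorem}

The fractal dimension measured in simulations is therefore $2-\xi=1.80350\ldots$. Note that $\xi<2\cdot\frac5{48}$, so an incoming and an outgoing arm attract each other polynomially.

Throughout the paper, for a real parameter $x$ we write
\begin{equation}\label{eq:cs}
y=\sqrt{1+12x},\qquad \cc=2\cos\frac{\pi y}{6},\qquad \sfs=2\cos\frac{\pi y}3=\cc^2-2,\qquad
p(\cc)=\cc^3+2\cc^2-\cc-3 .
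\end{equation}
As $x$ goes from $0$ to $\frac14$, $\cc$ decreases from $\sqrt3$ to $1$. The cubic $p$ has a single real root $1.1478\ldots$. At this root $\cc(\sfs+1)=-(2\sfs+1)$, and squaring gives $\sfs^3+\sfs+1=0$. So $\xi$ is the smallest real zero of $x\mapsto p(\cc)$.

Since $p$ is irreducible and has non-real roots, $e^{i\pi y/6}$ at $x=\xi$ is algebraic but not a root of unity. By the Gelfond--Schneider theorem $\xi$ is transcendental, like the backbone exponent \cite{NQSZ}. Comparing \eqref{eq:xi} with the $\kappa=6$ formula in \cite{ASYZ}, we also see that $\xi$ is the nested-path exponent of percolation at weight $a=1+s_*=0.3176\ldots$.

\subsection{Boundary touching for strongly connected clusters}\label{sub:touch}

A percolation cluster that comes close to a boundary is very likely to touch it. For an SCC this is not clear, because an incoming and an outgoing path must reach the same boundary vertex. Our second result is a crossing estimate of this kind. Lattice domains and contacts are defined in Section~\ref{sub:dom}.

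\begin{theorem}\label{thm:rsw}
There are $\ell_0,c>0$ with the following property. Let $D$ be a simply connected lattice domain with one boundary arc contracted to a vertex $o$. Let $J$ be another boundary arc, at extremal distance at most $\ell_0$ from the first. Then the SCC of $o$ has a contact with $J$ with probability at least $c$.
\end{theorem}

We deduce Theorem~\ref{thm:main} from an exact formula for touching probabilities. A \emph{hull} is a compact connected set $\Lambda$ with connected complement and with $0$ in its interior. Let $\CR(\Lambda)$ be the conformal radius, seen from $0$, of the interior component containing $0$. Let $\Rad(\Lambda)=\max_\Lambda|z|/\CR(\Lambda)$. Let $\nu$ be Werner's measure \cite{Wer} on filled self-avoiding loops around $0$, normalized so that $\log\CR$ is distributed according to Lebesgue measure. We write $\bbE_\nu$ for expectation under its shape law.

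For a hull $\Lambda$ in the unit disk $\bbD$, approximate $\bbD\setminus\Lambda$ by a lattice annulus of mesh $\delta$ and contract its outer boundary to a vertex $z$.

\begin{theorem}\label{thm:formula}
Every sequence $\delta\to0$ has a subsequence along which, for every $\Lambda$ and every choice of approximations, the probability that the SCC of $z$ has a contact with the inner boundary converges to a limit $V(\Lambda)$. For every such limit and every $x<\xi$,
\begin{equation}\label{eq:formula}
\int_{\Lambda\subset\bbD}V(\Lambda)\,\CR(\Lambda)^{-x}\,\nu(d\Lambda)
=\bbE_\nu[\Rad^x]\;\frac{(\cc+1)(3-\cc^2)}{x\,p(\cc)} .
\end{equation}
The integral is infinite for $x\ge\xi$.
\end{theorem}

At $x=0$ the right side is understood as a limit.

\subsection{Overview of the proof}\label{sub:over}

Condition an oriented graph on having no directed cycle through a root $o$, and let $O$ be the set reachable from $o$. Reversing arrows shows that a vertex is as likely to lie in $O$ as to lie outside $O$ with its SCC adjacent to $O$. The conditioned model is percolation with weight $2$ for each cluster next to $o$, an instance of the boundary loop weights of \cite{JS}. By planar duality this is weight $\frac12$ for each dual cluster. That weight arises outside an interface of the fuzzy Potts model, in which dual clusters are colored by fair coins, and these interfaces have a known scaling limit.

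Averaging the identity over the interfaces gives an integral equation for $V$. Werner's uniqueness theorem turns it into a convolution equation, which is solved by \eqref{eq:formula}.

The identity involves adjacency on the lattice scale. To pass to the limit we must show that an SCC which nearly touches a rough boundary does touch it. This is the main technical step. We represent the boundary of an SCC as a loop-erased percolation interface and explore it in a Markovian way. Tracking the probability of two disjoint crossings along the exploration shows that it is attracted to the boundary.

The representation is a probabilistic form of the decomposition of matroid bases in \cite{EL}. Loop-erased percolation interfaces were introduced and simulated by Kennedy \cite{Ken}.

\subsection{Outlook and perspectives}\label{sub:out}

\begin{itemize}
\item We do not construct a scaling limit of the SCCs, and we do not prove that $V$ is conformally invariant. Only its $\nu$-averages are identified.
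\item The one-arm exponent of the fuzzy Potts model is computed in \cite{LSYZ}. For $q=1$, formally setting the probability of the arm's color equal to $-1$ turns their equation into $\sin\frac{3\pi y}4+2\sin\frac{\pi y}{12}=0$, of which $x=\xi$ is a root. We do not use this observation. It would be interesting to justify the analytic continuation directly.
\item It would be desirable to have a discrete explanation for the coincidence with a nested-path exponent, and to treat the other directed lattices of \cite{NGZ}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

Constants $c,C$ are positive and may change from line to line. We write $\omega$ for Bernoulli bond percolation with $p=\frac12$.

\subsection{Lattice domains and crossing estimates}\label{sub:dom}

Each edge $e$ of $\delta\bbZ^2$ is a diagonal of a square, its \emph{diamond}, whose other diagonal is the dual edge $e^*$. Every side of a diamond joins a primal vertex to a dual vertex. Percolation interfaces cross sides and turn inside diamonds.

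A lattice \emph{domain} or \emph{annulus} is a finite union of diamonds with simply or doubly connected interior. We identify it with the graph of its edges, and boundary points are prime ends. Primal vertices are identified along a \emph{wired} arc, and dual vertices along a \emph{free} arc. A primal vertex is a \emph{contact} with an arc $J$ if it shares a side with a dual vertex on $J$.

We use the crossing estimates of \cite{DMT}, referred to as RSW. Two arcs at extremal distance $\ell$ are joined by an open path with probability between $c(\ell)$ and $Ce^{-c\ell}$, and the same holds for dual paths.

Orient $e^*$ by rotating $e$ by a right angle. When we explore the set reachable from a given set, each edge is examined once and is usable with probability $\frac12$. Hence reachable sets, and extremal crossings or circuits with a prescribed direction, have the same laws as in $\omega$. The unexamined edges remain uniform.

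\begin{theorem}[\cite{OAI}]\label{thm:CI}
In every Jordan domain, the interface loops of $\omega$ converge in law to nested $\mathrm{CLE}_6$ as $\delta\to0$.
\end{theorem}

More precisely, \cite{OAI} proves convergence of the Dobrushin interface to $\mathrm{SLE}_6$ in Jordan domains, and of the whole-plane loop ensemble. The version above follows by the construction of \cite{CN}.

A sequence of domains $D_n$ with conformal maps $\psi_n:D_n\to\bbH$ is \emph{fine} if the distance from $\psi_n^{-1}(i)$ to $\partial D_n$ tends to infinity in lattice units.

\begin{lemma}\label{lem:G}
Along a fine sequence, the probability of two edge-disjoint open paths between the arcs mapped to $(-\infty,t]$ and $[x,x']$ converges to $G(\eta)$, where $\eta=\frac{x'-x}{x'-t}$. Moreover $G(\eta)=c_0\eta+o(\eta)$ as $\eta\to0$, with $c_0>0$.
\end{lemma}

\begin{proof}
The event fails exactly when the dual clusters of the other two arcs coincide or are separated by a single edge. By the six-arm estimate, in a Jordan domain it converges to the event that the two limiting clusters are disjoint. So the limit is the same as on the triangular lattice. There, color switching \cite{SW} identifies it with the probability of an open crossing with a closed crossing above it.

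By Watts' formula \cite{Dub}, both colors cross with probability $\frac{\sqrt3}{2\pi}\eta+O(\eta^2)$. The two possible orders occur together with probability $o(\eta)$, by Reimer's inequality \cite{Rei}. Thus $c_0=\frac{\sqrt3}{4\pi}$.

For a general fine sequence, take a slightly smaller quad in conformal coordinates. Its extremal crossings, primal or dual, extend to the true boundary with probability close to one, by RSW in nested half-annuli around their endpoints. This gives both bounds.
\end{proof}

\subsection{Fuzzy Potts loops}

Let $\Omega\ni0$ be a Jordan domain, approximated by a union of faces with wired boundary. In this subsection and in Section~\ref{sec:formula}, the lattice is shifted so that $0$ is the center of a face. Color each dual cluster red or blue by a fair coin, which colors the faces.

A \emph{red loop} is the outer boundary of a maximal edge-connected set of red faces, provided it surrounds $0$ and avoids the boundary. It is a simple open circuit. Let $\mu^\delta_\Omega$ be the intensity measure of red loops. Let $\mu^{1,\delta}_\Omega$ be that of the red loops joined to the boundary by an open path.

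\begin{proposition}\label{prop:fuzzy}
On loops of diameter bounded below and at distance bounded below from $\partial\Omega$, these measures converge to conformally invariant measures $\mu_\Omega$ and $\mu^1_\Omega$. For $x<0$,
\begin{equation}\label{eq:mu}
\mu^1_\bbD[\CR^{-x}]=A\,\frac{2}{(\cc+1)\sfs},\qquad
\mu_\bbD[\CR^{-x}]=A\,\frac{2\sfs+\cc+1}{(\cc+1)(\sfs^2-1)},
\end{equation}
where $A=\frac{\sqrt6}{8}S_3/S_4$ and $S_k=\sin\frac{k\pi y}{12}$.
\end{proposition}

\begin{proof}
Given Theorem~\ref{thm:CI}, \cite[Section 4]{KL} shows that the color interfaces converge, jointly with the percolation loops, to the CLE percolation interfaces of \cite{MSW}. Distinct red loops are edge-disjoint, so by RSW and the BK inequality the number of large ones has an exponential tail. Hence the intensities converge. A red loop is joined to the boundary exactly when it surrounds the outermost dual cluster that surrounds $0$, and this property passes to the limit.

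The limit around $0$ is described by the following iteration; see \cite[Section 2.1]{LSYZ}. For each step we record the moment of order $-x$ of the ratio of conformal radii, from \cite[Theorems 1.6 and 1.8]{LSYZ} and \cite{SSW}.
\begin{enumerate}
\item[(a)] In a domain with free boundary for the dual clusters, sample $\mathrm{BCLE}_{8/3}(-\frac53)$ and take the loop around $0$. It is either a color interface or not. Each case has moment $2A$.
\item[(b)] Inside that loop sample $\mathrm{BCLE}_6(-\frac12)$. If $0$ is in a false loop, with moment $\frac4{\sqrt6}S_1/S_6$, return to (a). If $0$ is in a true loop, with moment $\frac2{\sqrt6}S_3/S_6$, this loop is the outer boundary of a dual cluster, and we go to (c).
\item[(c)] Pass to the hole of that cluster containing $0$, with moment $1/\sfs$, and return to (a).
\end{enumerate}
The loop in the first step (a) touches $\partial\bbD$. Later ones do not. Indeed, they lie inside a limit of open or dual circuits. If such a limit touched the boundary, the lowest crossing of some boundary rectangle would touch the bottom side. This does not happen, because that crossing is an $\mathrm{SLE}_{8/3}$ variant with weight $-\frac23$ on that side \cite{MS}.

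Put $Q=\cc(\cc-1)(\cc+2)$. We have $S_3=(\cc+1)S_1$ and $S_4S_6/S_3^2=Q/(\cc+1)$. So steps (a) and (b) together have moment $\beta=2/Q$ for a false loop and $\beta'=(\cc+1)/Q$ for a true loop. Note that $1-\beta=\sfs\beta'$.

By symmetry, half of the interfaces after the first step are red inside. Those joined to the boundary are the ones found before any step (c). With $\gamma=\beta+\beta'/\sfs$, the two transforms are therefore $A\beta/(1-\beta)$ and $A\gamma/(1-\gamma)$. These simplify to \eqref{eq:mu}.
\end{proof}

\subsection{Werner's measure}\label{sub:werner}

A measure on hulls satisfies \emph{conformal restriction} if every conformal map $\Omega\to\Omega'$ of simply connected domains fixing $0$ sends its restriction to $\{\Lambda\subset\Omega\}$ to its restriction to $\{\Lambda\subset\Omega'\}$. By \cite[Section 3]{Wer}, any such measure with finite mass on $\{\Lambda\subset\bbD,\ \Lambda\not\subset\frac12\bbD\}$ is a multiple of $\nu$. The statement there concerns loops, but its proof uses only their fillings.

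Under $\nu$, the shape $\Lambda/\CR(\Lambda)$ is independent of $\CR(\Lambda)$. Also $\Rad$ is comparable to the exponential of the electrical thickness. Thus \cite[Theorem 1.3]{ACSW} gives $\bbE_\nu[\Rad^x]<\infty$ for $x<\frac23$. Integrating over the scale,
\begin{equation}\label{eq:nuhat}
\int_{\Lambda\subset\bbD}\CR(\Lambda)^{-x}\,\nu(d\Lambda)=-\frac{\bbE_\nu[\Rad^x]}{x}\qquad(x<0).
\end{equation}

\section{Exact identities for random orientations}\label{sec:id}

\subsection{Strongly connected clusters from percolation}

Let $G$ be a finite graph. Examine the edges of $\omega$ one at a time, in an order that may depend on the states already seen. Contract each open edge and delete each closed edge. Then restore the edges in reverse order. Put a restored edge in a set $F$ if its endpoints, in the current graph, coincide or are joined by edges already in $F$.

\begin{lemma}\label{lem:couple}
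The set $F$ has the law of the set of edges lying on directed cycles in a uniform orientation of $G$. Moreover, $F$ contains every edge on an open cycle of $\omega$.
\end{lemma}

\begin{proof}
Let $e=uv$ be the first edge. Fix an orientation of the other edges, and consider which of them lie on directed cycles. Suppose exactly one of $u\to v$ and $v\to u$ holds without $e$. Then one direction of $e$ gives the same answer as in $G/e$, and the other gives the same answer as in $G\setminus e$. If both or neither hold, then $G/e$, $G\setminus e$ and the two directions all give the same answer.

So the cyclic edges other than $e$ are an equal mixture of those of $G/e$ and of $G\setminus e$. The edge $e$ is cyclic exactly when $u$ and $v$ are joined by other cyclic edges. The first claim follows by induction.

For the second claim, an edge other than $e$ on an open cycle is still on an open cycle after $e$ is processed, so it is in $F$ by induction. If $e$ is on an open cycle, the rest of that cycle joins its endpoints in $F$.
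\end{proof}

In particular, the components of $F$ are distributed as the SCCs.

Now let $D$ be a domain with a wired arc and a free arc meeting at sides $a$ and $b$. Let $P$ be the interface of $\omega$ from $a$ to $b$. Let $K$ be its chronological loop erasure, where a loop is erased whenever the path returns to a diamond that it still contains.

\begin{lemma}\label{lem:LE}
The path $K$ has the law of the interface between the SCC of the wired arc and the dual SCC of the free arc.
\end{lemma}

\begin{proof}
Examine first the diamonds of $P$, starting from $b$. They are then restored last, in the order of their last visits by $P$.

Give the edges not yet restored their states in $\omega$, and the others their states in $F$. The rule for restoring $e$ picks the state for which the two arcs in its diamond belong to different curves. So if the current interface passes through $e$ once, nothing changes. If it passes twice, $e$ is flipped and the part between the two visits splits off as a closed loop. This is chronological erasure.
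\end{proof}

\begin{lemma}\label{lem:glue}
Take two disjoint annular regions whose conformal geometry, and that of the region between them, is bounded. In each, take the counterclockwise directed circuit nearest to the other region. If the mesh is small enough, then with probability at least $c$ both circuits exist and are strongly connected in the region between them. This event and the two circuits are determined without examining any edge beyond the circuits.
\end{lemma}

\begin{proof}
First explore the two \emph{farthest} counterclockwise circuits, from their far sides, and contract them. By RSW and Lemma~\ref{lem:couple}, they exist and are strongly connected with probability at least $c$, since two disjoint open paths between them form a cycle. The connecting paths meet the nearest circuits. The last assertion holds because the nearest circuits are found by exploring from the region between.
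\end{proof}

\subsection{An arrow-reversal identity}

Let $o\ne z$ be vertices of a finite graph $G$. Let $O$ be the set reachable from $o$, including $o$, and let $X$ be the SCC of $z$. Write $X\sim O$ if an edge joins the two sets.

\begin{proposition}\label{prop:reverse}
Under the uniform law on orientations with no directed cycle through $o$,
\[
\bbP[z\in O]=\bbP[z\notin O,\ X\sim O].
\]
\end{proposition}

\begin{proof}
We first show that, among all orientations, the events
\[
E_1=\{o\to z,\ z\not\to o\}\qquad\text{and}\qquad E_2=\{o\not\to z,\ X\sim O\}
\]
have equal size. Reversing all arrows maps $E_1$ to $\{z\to o,\ o\not\to z\}$. Fix the set $I\not\ni o$ of vertices that can reach $z$, and fix the orientation inside $I$. This determines $X\subset I$. The edges leaving $I$ point outward, and the orientation of $G\setminus I$ is free. Now $z\to o$ holds exactly when $X$ has a neighbor in $G\setminus I$ that can reach $o$ within $G\setminus I$. Reversing the arrows in $G\setminus I$ turns this into $X\sim O$.

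Let $\Delta(G)$ be the difference between the sizes of $E_1$ and $E_2$ among orientations with no cycle through $o$. Decomposing an arbitrary orientation according to the SCC $S$ of $o$ gives
\[
0=\sum_{S\ni o,\ S\not\ni z}\#\{\text{strongly connected orientations of }G[S]\}\;\Delta(G/S),
\]
where loops at the root are discarded. By induction on the number of vertices, $\Delta=0$.
\end{proof}

\section{Boundary touching estimates}\label{sec:touch}

\subsection{Proof of Theorem~\ref{thm:rsw}}

Let the wired arc run from the side $b$ to the side $a$. Map $D$ to $\bbH$ by $\psi$, sending the wired arc to $(-\infty,0]$ and $J$ to $[1,R]$. A small extremal distance means that $R$ is large. Let $\varrho$ be the distance from $\psi^{-1}(i)$ to $\partial D$ in lattice units, and let $f(D)$ be the probability in the theorem. By Lemma~\ref{lem:LE}, $f(D)$ is the probability that $K$ crosses a side whose dual endpoint is on $J$.

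\medskip\noindent\textbf{An exploration of $K$.}
Let $e$ be the diamond at $a$. Its primal vertices are $o$, which is wired, and $v$. Its dual vertices are $o^*$, which is free, and $v^*$. Without examining $e$, follow the interface of $\omega$ from the side $vv^*$ until it returns to $e$. There are two cases.
\begin{itemize}
\item \emph{Left step.} The vertex $v$ is joined to $o$ in $\omega\setminus e$. The curve traced bounds the dual cluster of $v^*$. We contract $e$.
\item \emph{Right step.} Otherwise the curve bounds the cluster of $v$. We delete $e$.
\end{itemize}
The other edges met are contracted or deleted according to $\omega$. Depending on $\omega(e)$, the path $P$ either ignores the curve or runs through it and returns to $e$, in which case the curve is erased. In both cases $K$ crosses $e$ and continues as the loop erasure of the remaining interface. We call $e$ a \emph{tip edge}. Its state is never examined.

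If a wired vertex is now a contact with $J$, we declare \emph{success} and set $f=1$. Otherwise we keep the component of unexamined diamonds adjacent to the far end of $J$. It is a domain of the same kind, with $J$ replaced by what remains of it. Then $f$ is a supermartingale along the exploration.

A \emph{round} consists of steps until success, or until the $\psi$-image of the removed set leaves the disk of radius $\frac12$. Let $\rad$ be the radius of that image, truncated at $\sqrt R$. Let $R'$ be the parameter of the new domain. By convention $R'=1$ if $\rad=\sqrt R$, and otherwise $R'=\infty$ on success.

Only the last step leaves the disk, and it follows an open or dual cluster of $\omega$. So for large $R$ and $\varrho$, RSW and the usual distortion bounds give
\begin{equation}\label{eq:tail}
\bbP[\rad>t]\le Ct^{-c},\qquad \log(R/R')\le 2\log(C\,\rad).
\end{equation}

\begin{lemma}\label{lem:drift}
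There is $M$ such that $\bbE[\min(\log(R'/R),M)]\ge1/M$ whenever $R\ge M$ and $\varrho\ge M$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a limiting round.}
Suppose not, and take a counterexample for each integer $M$. This is a fine sequence. Let $g$ map the complement of the removed set onto $\bbH$, with $g(z)-z\to0$ at infinity. Extend $g$ to the removed part of $[0,\infty)$ as a constant. Let $\tau$ be the image of the new tip, and let $\sigma\le\tau$ be the image of the end of what remains of the old wired arc. Put $d=g(1)-\tau$, with $d=0$ on success.

Pass to a subsequence along which $\sigma$, $\tau$, $\rad$, the half-plane capacity and the values of $g$ at rational points converge jointly in law. Since $R'=(g(R)-\tau)/d$, the variable $\log(R'/R)$ converges to $-\log d$. By \eqref{eq:tail} its negative part is uniformly integrable. Hence $\log d$ is integrable and
\begin{equation}\label{eq:contra}
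\bbE[-\log d]\le0 .
\end{equation}
In particular, success has vanishing probability.

The removed set contains a piece of an interface of $\omega$ whose image has diameter at least $\frac18$. This is either one of the traced curves or the initial part of $P$. By RSW such a piece is unlikely to stay in a thin strip along the real line. So the limiting capacity is almost surely positive, and therefore $g(1)>1$ and $\sigma\le0$. It follows that
\begin{equation}\label{eq:push}
d>1\quad\text{on }\{\sigma=\tau\}.
\end{equation}

\textbf{Step 2: counting double crossings.}
Fix a large integer $T$, and cut $[1,T]$ into arcs $J_i=[x_i,x_{i+1}]$ of rational length $\eps$. Let $\mathcal T_i$ be the event that $\omega$ has two edge-disjoint open paths from $J_i$ to the original wired arc. By Lemma~\ref{lem:G}, the sum $\sum_i\bbP[\mathcal T_i]$ tends to $c_0\log T$ if we first take the limit of Step 1 and then let $\eps\to0$.

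Now condition on the round. Only the last step can reach $J$, and in the absence of success it must then be a right step. An open path can leave the cluster removed in a right step only through its tip edge. There are three cases.
\begin{itemize}
\item If $J_i$ has been removed entirely, $\mathcal T_i$ is impossible.
\item At most one $J_i$ is partly removed. There $\mathcal T_i$ requires a crossing of the new domain from the rest of $J_i$. Its probability tends to $0$ with $\eps$.
\item If $J_i$ is intact, $\mathcal T_i$ requires two disjoint crossings from $J_i$ to the new wired arc. In the limit these have probability $G(\eta_i)$, where $\eta_i=\frac{g(x_{i+1})-g(x_i)}{g(x_{i+1})-\tau}\le\eps/d$.
\end{itemize}
The sum $\sum_iG(\eta_i)$ is at most $C\log\frac{g(T)-\tau}{d}$, and it tends to $c_0\log\frac{g(T)-\tau}d$ as $\eps\to0$.

\textbf{Step 3: a strict gain.}
Suppose $\sigma<\tau$. Let $\mathcal B$ be the event that the new domain has a dual crossing from $[\sigma,\tau]$ to $[g(1)+2,\infty)$ which avoids a small fixed neighborhood of $[\frac{\sigma+\tau}2,g(1)+1]$.

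Such a crossing ends next to an open edge $e'$ that borders the dual cluster removed in some left step. With conditional probability $\frac12$, the tip edge of that step is closed in $\omega$. The dual cluster is then joined in $\omega$ to the free arc of that time. That arc is itself dual-connected to the original free arc, around the clusters removed in right steps.

We thus obtain a dual path that crosses only one open edge, namely $e'$. It separates the original wired arc from every $J_i$ with $g(J_i)\subset[g(1),g(1)+1]$. For these $i$, the event $\mathcal T_i$ therefore has conditional probability at most $\frac12$ on $\mathcal B$.

By RSW, $\mathcal B$ has probability bounded below in terms of $\sigma,\tau,g(1)$. Explore its outermost crossing and apply Lemma~\ref{lem:G} in the unexamined region below it. This shows that $\mathcal B$ and two crossings from $J_i$ occur together with probability at least $c(\sigma,\tau,g(1))\,\eta_i$.

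Summing over $i$ and using dominated convergence, we get
\[
c_0\log T\le c_0\,\bbE\Big[\log\frac{g(T)-\tau}{d}\Big]-\bbE\big[\Gamma;\ g(T)\ge g(1)+1\big],
\]
where $\Gamma\ge0$ does not depend on $T$ and is positive on $\{\sigma<\tau\}$. Since $g(T)-\tau\le T+C\,\rad$, letting $T\to\infty$ gives $c_0\bbE[-\log d]\ge\bbE[\Gamma]$.

With \eqref{eq:contra}, this forces $\bbE[\log d]=0$ and $\sigma=\tau$ almost surely. That contradicts \eqref{eq:push}.
\end{proof}

\begin{lemma}\label{lem:neck}
There is $R_0$ such that $f(D)\ge c(M)$ whenever $R\ge R_0$ and $\varrho\le M$.
\end{lemma}

\begin{proof}
The wired arc and $J$ both have harmonic measure at least $c$ from $\psi^{-1}(i)$. By Beurling's estimate they are joined by a chain of at most $C(M)$ diamonds. Take a shortest primal path from the wired arc to a contact with $J$. It has at most $C(M)$ edges, and none of them has a dual endpoint on $J$.

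If an edge of this path had both dual endpoints on the free arc, its dual edge would separate $J$ from the wired arc. This would bound their extremal distance from below, which is impossible for large $R$. So every edge of the path has a dual endpoint off the free arc. The diamonds around that endpoint give a cycle of length at most four through the edge, in the graph with the wired arc contracted.

All these cycles are open with probability at least $c(M)$. Lemma~\ref{lem:couple} then puts the contact in the SCC of $o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rsw}]
Take $M\ge R_0$ as in Lemma~\ref{lem:drift}, which remains true when $M$ is increased. By that lemma and \eqref{eq:tail}, there is $\alpha>0$ such that $\bbE[(R')^{-\alpha}]\le R^{-\alpha}$ whenever $R,\varrho\ge M$.

Start with $R\ge2^{1/\alpha}M$, and perform rounds until success, or $R<M$, or $\varrho<M$. This terminates because $D$ is finite. By optional stopping, we end with $R<M$ with probability at most $\frac12$. In the other cases $f\ge c(M)$, by Lemma~\ref{lem:neck}.
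\end{proof}

\subsection{Absence of near misses}

Let $\Lambda\subset\bbD$ be a hull. Let $A_\delta$ be lattice annuli, with the fixed approximation of $\partial\bbD$ as outer boundary, converging to $\bbD\setminus\Lambda$ in the Carath\'eodory sense. Contract the outer boundary to $z$, and let $X$ be the SCC of $z$. Contacts are now contacts with the inner boundary.

We use the conformal coordinates of a cylinder of circumference one, with the inner boundary at height $0$. Put $B(p,r)=(p-r,p+r)\times(0,r)$.

Let $\mathcal D(p;r,r')$ be the event that $B(p,r')\setminus B(p,r)$ is crossed by two vertex-disjoint directed paths, in any directions, and by a directed dual path between them. Exploring the lower primal crossing first, the two primal paths have probability at most $Cr/r'$ in the limit, by Lemma~\ref{lem:G}. Reimer's inequality and RSW then give $c_1>0$ with
\begin{equation}\label{eq:three}
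\limsup_{\delta\to0}\bbP[\mathcal D(p;r,r')]\le C(r/r')^{1+c_1}.
\end{equation}

\begin{lemma}\label{lem:stable}
If $\mathcal D(p;r,r')$ fails, reachability between vertices outside $B(p,r')$ is the same whether $B(p,r)$ is kept, removed or contracted.
\end{lemma}

\begin{proof}
Suppose $x\to x'$ holds with the box contracted but not with the box removed. A path from $x$ to the box and a path from the box to $x'$ are then vertex-disjoint outside the box. No directed path leads from the first to the second in the region between them. By duality, this region contains a directed dual crossing.
\end{proof}

\begin{proposition}\label{prop:near}
For every $N\ge1$,
\[
\lim_{\eps\to0}\limsup_{\delta\to0}\bbP[X\text{ reaches height }\eps\text{ but has fewer than $N$ contacts}]=0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: good scales.}
Fix $\theta>0$ with $(1+c_1)(1-\theta)>1$, and a small $\eta>0$. Let $r_j=r_0(\eta/4)^j$ with $r_0$ small. At scale $j$ use a grid of centers of spacing about $r_j/10$. Call $(j,p)$ \emph{good} if none of the three events
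\[
\mathcal D(p;r_j,r_j/\eta),\qquad \mathcal D(p\pm r_j;2\eta^2r_j,r_j/4)
\]
occurs. This fails with probability at most $C\eta^{1+c_1}$.

For a center $p$ at scale $n$, let $p_j$ be the nearest center at scale $j$. The events for the pairs $(j,p_j)$, $1\le j\le n$, use disjoint sets of edges. So the probability that some $p$ has fewer than $\theta n$ good scales is at most
\[
C(4/\eta)^n\,2^n\,(C\eta^{1+c_1})^{(1-\theta)n}.
\]
This tends to $0$ as $n\to\infty$ if $\eta$ is small.

Writing $r=r_j$, let $\mathcal E(j,p)$ be the event that:
\begin{enumerate}
\item[(i)] there are directed paths from $z$ to $B(p,r/2)$ and back that avoid the two boxes $B(p\pm r,2\eta^2r)$;
\item[(ii)] with $B(p,r)$ contracted, the SCC of $z$ has fewer than $N$ contacts outside $B(p,r/\eta)$.
\end{enumerate}
Let $q_n$ be the upper limit, as $\delta\to0$, of the probability in the proposition with $\eps=r_n/10$. On that event, Lemma~\ref{lem:stable} shows that $\mathcal E(j,p_j)$ holds at every good scale of a center $p$ approached by $X$. Thus
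\begin{equation}\label{eq:many}
\theta n\,(q_n-o_n(1))\le\limsup_{\delta\to0}\sum_{j\le n}\sum_p\bbP[\mathcal E(j,p)].
\end{equation}

\textbf{Step 2: creating contacts.}
Let $\mathcal C(j,p)$ be the event that $X$ has $N+2$ contacts in $B(p,r)$ at mutual distances at least $r/(5N+10)$, and fewer than $N$ contacts outside $B(p,r/\eta)$. We claim that $\bbP[\mathcal C(j,p)]\ge c\,\bbP[\mathcal E(j,p)]$ for small $\delta$, with $c$ depending only on $\eta$ and $N$.

Let $Q=[p-(1-\eta^2)r,\,p+(1-\eta^2)r]\times[\eta^2r,(1-\eta^2)r]$. With probability at least $c$ there is a counterclockwise directed circuit around $Q$ within $(p-r,p+r)\times(\eta^2r/2,r)$. Explore the innermost one, $\gamma$.

In $[p-r/2,p+r/2]$ choose $N+2$ intervals whose lengths and mutual distances are at least $r/(4N+8)$. Join their endpoints vertically to $\gamma$. This cuts out $N+2$ disjoint unexamined domains. In each, the extremal distance between $\gamma$ and the inner boundary is at most $(4N+8)\eta^2$, which is less than $\ell_0$ for small $\eta$. By Theorem~\ref{thm:rsw}, with probability at least $c$ each domain contains a contact that is strongly connected to $\gamma$.

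Replace the arrows on and inside $\gamma$, and in these domains, by independent ones. The resulting orientation is uniform and independent of the construction. Suppose it satisfies $\mathcal E(j,p)$. Followed from $z$, the paths in (i) meet $\gamma$ before they use any replaced edge, because they avoid the two corner boxes. So $\gamma\subset X$ in the original orientation. Condition (ii) does not depend on the edges in $B(p,r)$. Hence $\mathcal C(j,p)$ holds, which proves the claim.

\textbf{Step 3: counting.}
Suppose $\mathcal C(j,p)$ and $\mathcal C(j',p')$ both hold, with $j'\ge j$. At least three of the separated contacts for $(j,p)$ must lie in $B(p',r_{j'}/\eta)$. This bounds both $j'-j$ and $|p-p'|/r_j$. So only boundedly many of these events occur together, and the right side of \eqref{eq:many} is bounded uniformly in $n$. Therefore $q_n\to0$.
\end{proof}

\begin{corollary}\label{cor:V}
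Every sequence $\delta\to0$ has a subsequence with the following property. For all $\Lambda$, $(A_\delta)$ and $N$, the probability that $X$ has at least $N$ contacts converges to a number $V(\Lambda)$ that depends only on $\Lambda$.
\end{corollary}

\begin{proof}
Consider polygons $U\Subset U'\Subset\bbD$ with rational vertices. Choose the subsequence so that, for all such pairs, the probability that the SCC of $z$ in $\bbD\setminus U$ meets $U'$ converges.

Given $\Lambda$ and $\eps'\ll\eps$, choose $U\supset\Lambda$ with boundary below height $\eps'$, and $U'$ with boundary between heights $\eps$ and $2\eps$. Cover the heights below $\eps'$ by $O(1/\eps')$ boxes $B(p,2\eps')$. By \eqref{eq:three}, the probability that some $\mathcal D(p;2\eps',\eps/2)$ occurs tends to $0$ with $\eps'$.

If none occurs, remove the boxes one at a time and apply Lemma~\ref{lem:stable}. Its proof is unaffected by the boxes already removed, since they cannot lie between the two primal crossings. So the part of $X$ above height $\eps/2$ is unchanged. Thus the probability for $(U,U')$ approximates $\bbP[X\text{ meets }U']$. By Proposition~\ref{prop:near}, this in turn approximates the probability of $N$ contacts.
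\end{proof}

The same approximation shows that $V$ is measurable.

\section{Derivation of the touching probability}\label{sec:formula}

\subsection{A lattice identity around a red loop}

Let $H$ be a red loop in $\Omega$, and let $z$ be the wired boundary vertex. Let $G_H$ be the graph of edges strictly outside $H$, together with a new vertex $o$ joined to every vertex of $H$.

Let $n_H$ be the number of open clusters of the exterior edges that contain a vertex of $H$. Mark each of them by an independent fair coin. Let $O$ consist of $o$ and the vertices of the marked clusters. Let $\Lambda$ be the union of $H$, its interior and the marked clusters.

\begin{lemma}\label{lem:law}
Given $H$, the set $O$ has the law of the set reachable from $o$ in a uniform orientation of $G_H$ with no directed cycle through $o$. On $\{z\notin O\}$, the intensity of $(H,O)$ does not depend on $\Omega$.
\end{lemma}

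\begin{proof}
The only constraint that the red loop puts on the exterior is that the $n_H^*$ dual clusters adjacent to $H$ be blue. This has probability $2^{-n_H^*}$. Planar duality gives $n_H+n_H^*=|H|+1$. So the combined weight $2^{-n_H^*}2^{-n_H}$ of colors and marks is constant.

The intensity of $(H,O)$ is thus a function of $H$ alone, times $m(O)2^{-e(O)}$. Here $e(O)$ is the number of exterior edges meeting $O$. The factor $m(O)$ counts the sets of exterior edges within $O$ that join every vertex of $O\setminus\{o\}$ to $H$. When $z\notin O$, none of this depends on $\Omega$.

By the exploration principle of Section~\ref{sub:dom}, $m(O)$ also counts the orientations of $G_H[O]$ in which all edges at $o$ point outward and every vertex is reachable from $o$. Each of these extends to an orientation of $G_H$ with reachable set $O$ and no cycle through $o$, and all such orientations arise this way. In the extension, the edges between $O$ and its complement are forced and the remaining edges are free. The two laws therefore agree.
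\end{proof}

Given $(H,O)$ with $z\notin O$, orient $G_H\setminus O$ uniformly, and let $X$ be the SCC of $z$. The diamonds of $G_H\setminus O$ have an outer component, which is a lattice annulus. The other components are attached to it by bridges and play no role. Proposition~\ref{prop:reverse} and Lemma~\ref{lem:law} give
\begin{equation}\label{eq:latt}
\bbP[z\notin O,\ X\sim O\mid H]=\bbP[z\in O\mid H]=\tfrac12\,\bbP[H\text{ is joined to }z\text{ in }\omega\mid H].
\end{equation}

If $X\sim O$, then $X$ has a contact with the inner boundary. The converse holds approximately.

\begin{lemma}\label{lem:adj}
We have $\bbP[z\notin O,\ X\not\sim O,\ X\text{ has at least $N$ contacts}\mid H]\le C/N$.
\end{lemma}

\begin{proof}
A contact $x$ lies on a unit square that has a vertex in $O$ or on $H$. If $X\not\sim O$, we can add to $O$ one or two vertices of that square, not in $X$, so that $O$ stays connected in $G_H$ and becomes adjacent to $X$. Keep the orientation of the remaining graph. Then $X$ is unchanged.

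Given $H$, a pair consisting of $O$ and an orientation of $G_H\setminus O$ has weight proportional to $m(O)$. The modification does not decrease $m(O)$. Afterwards all adjacencies between $X$ and $O$ are within bounded distance of $x$. So each image arises from boundedly many choices of the configuration and $x$. Summing over the contacts $x$ proves the bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

The first assertion is Corollary~\ref{cor:V}. Fix a subsequence as there.

\medskip\noindent\textbf{Step 1: the limiting intensity of $(H,\Lambda)$.}
By Lemma~\ref{lem:law} there is a single measure $\mathcal M^\delta$ on pairs $(H,\Lambda)$ whose restriction to $\{\Lambda\subset\Omega\}$ is the intensity in $\Omega$ on $\{z\notin O\}$. By the second equality in \eqref{eq:latt}, the $H$-marginal of this restriction is $\mu^\delta_\Omega-\frac12\mu^{1,\delta}_\Omega$.

Pass to a further subsequence along which $\mathcal M^\delta$ converges, on pairs with $\Lambda$ bounded and the diameter of $H$ bounded below. Here $\Lambda$ carries the Hausdorff topology, and we fill it after taking the limit. Call the limit $\mathcal M$. On loops inside $\Omega$, Proposition~\ref{prop:fuzzy} gives
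\[
\mathcal M(H\in\cdot\,,\Lambda\subset\Omega)\le\mu_\Omega-\tfrac12\mu^1_\Omega\le\mathcal M(H\in\cdot\,,\Lambda\subset\overline\Omega).
\]
Apply the second inequality to the conformal images of $r\bbD$ in $\Omega$, and let $r\uparrow1$. By conformal invariance we obtain
\begin{equation}\label{eq:M}
\mathcal M(H\in\cdot\,,\Lambda\subset\Omega)=\mu_\Omega-\tfrac12\mu^1_\Omega .
\end{equation}
The events $\{H\in B,\ \Lambda\subset\Omega\}$ determine $\mathcal M$. Since the right side of \eqref{eq:M} is conformally invariant, $\mathcal M$ satisfies conformal restriction as a measure on pairs.

Let $n(t)=\mathcal M(\Lambda\subset\bbD,\ \CR(H)\ge e^{-t})$. Taking $x=-1/t$ in \eqref{eq:mu} shows that $n(t)=O(t)$. By scale invariance, $n(t)-n(t-\log2)$ increases to $\mathcal M(\Lambda\subset\bbD,\ \Lambda\not\subset\frac12\bbD)$. This mass is therefore finite.

\medskip\noindent\textbf{Step 2: factorization.}
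The variable $\Theta=\log(\CR(\Lambda)/\CR(H))\ge0$ is unchanged by conformal maps that are defined near $\Lambda$ and fix $0$. So for each Borel set $B$, the measure $\mathcal M(\Theta\in B,\ \Lambda\in\cdot)$ satisfies conformal restriction. By Section~\ref{sub:werner} it is a multiple of $\nu$. Hence $(\Lambda,\Theta)$ has law $\nu\otimes\pi$ for a finite measure $\pi$.

\medskip\noindent\textbf{Step 3: the convolution equation.}
Take $\Omega=\bbD$, and integrate \eqref{eq:latt} against a continuous test function $\varphi(H)$ supported on large loops away from $\partial\bbD$. By scale invariance, $\mathcal M$ gives no mass to hulls in $\overline\bbD$ that touch $\partial\bbD$. Hausdorff convergence of $\Lambda$ implies Carath\'eodory convergence of the outer annuli.

We may therefore apply Corollary~\ref{cor:V}, and then Lemma~\ref{lem:adj} with $N\to\infty$, to get
\[
\mathcal M[\varphi(H)V(\Lambda);\ \Lambda\subset\bbD]=\tfrac12\mu^1_\bbD[\varphi].
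\]
By monotone convergence we may take $\varphi=\CR^{-x}$ with $x<0$. Write $\widehat V(x)$ for the left side of \eqref{eq:formula}, $\widehat\nu(x)$ for \eqref{eq:nuhat}, and $\widehat\pi(x)=\int e^{x\theta}\pi(d\theta)$. The last display, \eqref{eq:M} and Step 2 give
\[
\widehat\pi\,\widehat V=\tfrac12\mu^1_\bbD[\CR^{-x}],\qquad
\widehat\pi\,\widehat\nu=\mu_\bbD[\CR^{-x}]-\tfrac12\mu^1_\bbD[\CR^{-x}].
\]
Dividing and inserting \eqref{eq:mu}, we find
\[
\frac{\widehat V}{\widehat\nu}=\frac{\sfs^2-1}{\sfs^2+(\cc+1)\sfs+1}
=\frac{(\cc^2-1)(\cc^2-3)}{(\cc-1)\,p(\cc)} .
\]
With \eqref{eq:nuhat}, this is \eqref{eq:formula} for $x<0$.

\medskip\noindent\textbf{Step 4: continuation.}
The right side of \eqref{eq:formula} is meromorphic in $\{\mathrm{Re}\,x<\frac23\}$. Its singularity at $0$ is removable, because $\cc=\sqrt3$ there. Its first real pole is $\xi$. The left side is the Laplace transform of a positive measure, so by Landau's theorem its abscissa of convergence is a singular point. The abscissa is therefore $\xi$, the identity holds for all $x<\xi$, and the integral diverges for $x\ge\xi$. \qed

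\section{The one-arm exponent: proof of Theorem~\ref{thm:main}}\label{sec:exp}

Let $u(r,r')$ be the probability that the annulus with radii $r<r'$ in $\bbZ^2$ is crossed by directed paths in both directions. Independence and Lemma~\ref{lem:glue} give
\begin{equation}\label{eq:qm}
c\,u(r_1,r_2)\,u(r_2,r_3)\le u(r_1,r_3)\le u(r_1,r_2)\,u(r_2,r_3)
\end{equation}
for $r_1$ large and $2r_1\le r_2\le r_3/2$. For the lower bound, apply the lemma to the annuli with radii $(r_2/2,r_2)$ and $(r_2,2r_2)$. The edges beyond the two circuits are unexamined, and each side contributes its own factor.

For integers $j\ge1$, let $U^+(j)$ and $U^-(j)$ be the upper and lower limits of $u(e^{-j}/\delta,1/\delta)$ as $\delta\to0$. Set them equal to $1$ for $j\le0$. Put
\[
v(j)=\int V(\Lambda)\,\mathbf 1\{\Lambda\subset\bbD,\ e^{-j-1}<\CR(\Lambda)\le e^{-j}\}\,\nu(d\Lambda).
\]
By Theorem~\ref{thm:formula} and uniqueness of Laplace transforms, $v$ does not depend on the subsequence defining $V$. Also $\limsup_j j^{-1}\log v(j)=-\xi$.

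Take any subsequence along which $V$ exists and each $u(e^{-j}/\delta,1/\delta)$ converges, say to $U(j)$. We claim that for large $j$,
\begin{equation}\label{eq:compare}
c\,U(j)\le v(j)\le C\sum_{t\ge0}e^{-t/2}\,U(j-t).
\end{equation}

For the upper bound, a contact requires crossings in both directions from $\partial\bbD$ to any disk containing $\Lambda$ in its interior. The shapes with $\Rad\ge e^{t}$ have probability at most $Ce^{-t/2}$.

For the lower bound, restrict to the shapes with $\Rad\le C$. Apply Lemma~\ref{lem:glue} to a thin conformal layer near $\Lambda$ and to a round annulus of radius comparable to $e^{-j}$ around it. Theorem~\ref{thm:rsw} gives a contact strongly connected to the inner circuit with probability at least $c$. Independently, the outer circuit is strongly connected to $z$ with probability at least $U(j)+o(1)$. This proves \eqref{eq:compare}.

The sequence $U^+$ is submultiplicative, so $U^+(j)=e^{-\xi^+j+o(j)}$ for some $\xi^+$, and $U^+(j)\ge e^{-\xi^+j}$. Both inequalities in \eqref{eq:compare} hold with $U^+$ in place of $U$. Since $\xi<\frac12$, they give $\xi^+=\xi$, and also $v(j)\ge ce^{-\xi j}$.

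Next fix $\theta\in(0,1)$. For a given $j$, choose the subsequence so that $U(k)=U^-(k)$ at $k=\lfloor(1-\theta)j\rfloor$. Then
\[
ce^{-\xi j}\le v(j)\le C\,U^-(k)+C\sum_{t>\theta j}e^{-t/2}U^+(j-t).
\]
The last sum is $o(e^{-\xi j})$. As $\theta$ is arbitrary, $U^-(j)=e^{-\xi j+o(j)}$ as well.

Thus for each $\eps>0$ and each large $L=e^j$, we have $L^{-\xi-\eps}\le u(r,Lr)\le L^{-\xi+\eps}$ for all large $r$. Iterating \eqref{eq:qm} yields $u(r_0,n)=n^{-\xi+o(1)}$ for every large fixed $r_0$.

If the SCC of $0$ reaches distance $n$, there are crossings in both directions from $r_0$ to $n$. Conversely, with probability at least $c$ there is a counterclockwise directed circuit between radii $n$ and $2n$. Explore the outermost one, which leaves its interior unexamined. With probability at least $c\,u(r_0,2n)$, a fixed box around $0$ is strongly connected and is joined to this circuit in both directions. This proves the first formula.

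For the second formula, the upper bound follows from independence in disjoint disks around $0$ and $x$. For the lower bound, apply Lemma~\ref{lem:glue} to disjoint annuli of radius comparable to $|x|$ around the two points. Then join each point to its circuit as above. \qed

\end{document}
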